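# Optimal Quantum-Proof Extractors from a Truncated Golfing Scheme

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seeded extractor turns an $n$-bit string of min-entropy $k$ into almost uniform bits. Against classical adversaries, a seed of length $O(\log(n/\varepsilon))$ suffices to extract any fixed fraction of the entropy with error $\varepsilon$. Whether the same holds against quantum side information has been open, even non-constructively. We give an explicit quantum-proof strong extractor with these parameters, for every min-entropy and every admissible error. The proof uses a truncated golfing scheme resembling the one with which Gross, Krahmer and Kueng partially derandomized PhaseLift. It allows an unbounded number of condensing steps to share a single budget of random bits.

## 1 Introduction

This paper concerns the task of turning a partially secret string $X\in\{0,1\}^n$ into a shorter, almost perfectly secret one. An adversary holds a quantum system $E$. The joint state is a family $(\rho_x)$ of positive semidefinite matrices, and it has *min-entropy at least $k$* if $\rho_x\le 2^{-k}\sigma$ for all $x$ and some density matrix $\sigma$. A map $\mathrm{Ext}:\{0,1\}^n\times\{0,1\}^d\to\{0,1\}^m$ is a *quantum-proof strong $(k,\varepsilon)$-extractor* if every such state satisfies

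$$\frac12\,\mathbb E_y\sum_z\big\|\rho^y_z-2^{-m}\rho_E\big\|_1\le\varepsilon,\qquad \rho^y_z=\sum_{x:\,\mathrm{Ext}(x,y)=z}\rho_x,\quad \rho_E=\sum_x\rho_x. \tag{1}$$

Here the *seed* $y$ is uniform. Such maps perform the privacy amplification step in quantum key distribution and in randomness expansion.

For classical $E$, the required seed length is known up to a constant factor. One needs $d\ge\log(n-k)+2\log(1/\varepsilon)-O(1)$ and $m\le k-2\log(1/\varepsilon)+O(1)$ [18]. Lu, Reingold, Vadhan and Wigderson [15] reached $d=O(\log n)$ and $m=\Omega(k)$ for constant error. Guruswami, Umans and Vadhan [12] reached $d=O(\log(n/\varepsilon))$ for all errors by the polynomial method; see also [7].

These results do not carry over automatically, since some classical extractors fail against quantum side information [9]. The general transfer theorems multiply the error by a factor exponential in $m$ or in $n-k$ [2, 14]. Constructions have therefore been examined one at a time. Almost universal hashing is quantum-proof, but its seed is longer than its output [23]. Trevisan's extractor [24] is quantum-proof by a theorem of De, Portmann, Vidick and Renner [6]. It extracts a constant fraction of the entropy with seed length $O(\log^2(n/\varepsilon))$. It also extracts $k^{0.99}$ bits with seed length $O(\log n)$, provided that $k=n^{\Omega(1)}$ and $\varepsilon=n^{-O(1)}$.

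More is known when the entropy is large. Ben-Aroya and Ta-Shma [1] obtained seed length $O(\log(n/\varepsilon))$ and linear output for entropy rate $k/n$ above $1/2$ and errors that are not too small. Recently, Cheng and Wu [3] obtained this seed length for constant entropy rate, together with sharper bounds for small $n-k$.

The general question is Problem 1 of Chung, Cohen, Vidick and Wu [4]. They announced a solution for most parameters, based on a claim that every classical condenser is quantum-proof. That preprint was later withdrawn because of an error, and nothing from it is used here. To our knowledge, even the existence of quantum-proof extractors with the parameters of [12] has remained open.

### 1.1 Truncated golfing as a tool for saving randomness

A natural approach is to shorten the source step by step while preserving its entropy. The number of steps grows with $n$. If each step must succeed with probability $1-\varepsilon$, each costs about $\log(1/\varepsilon)$ seed bits, and the total is too large.

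Gross, Krahmer and Kueng [11] met a related difficulty when they replaced Gaussian measurements by spherical designs in phase retrieval. Their version of the golfing scheme [10] works on a residual and spends fresh randomness in each iteration, or *leg*. Large contributions are removed by a truncation that depends on the current residual, and a high moment shows that little is removed. Individual legs may fail, as long as enough of them succeed.

Our mechanism is similar, although spherical designs themselves play no role. A spectral truncation splits the state into a part on which a condensing step has succeeded and a residual on which it has failed. The residual is again a valid source, and a high moment bounds its weight.

There is an important difference. In [11] the scheme lives inside a proof, so failed legs can be discarded. An extractor cannot tell which legs failed, and must keep the data for both outcomes. We arrange the outcomes as a biased random walk whose paths recombine. This keeps the data short, while the seed bits spent on failed legs add up in the exponent of the error.

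Several ideas are borrowed. Spectral splitting of quantum min-entropy appears in König and Renner [13], and backtracking walks appear in computation with noisy queries [8]. Our three condensing steps are modelled on the condenser of Ta-Shma, Umans and Zuckerman [22], the win–win argument of Reingold, Shaltiel and Wigderson [20], and the linear mergers of [15, 19]. The recursion in Lemma 10 is that of [12].

### 1.2 Main result

**Theorem 1 (Main Theorem).** *For every $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following property. Let $0<\varepsilon\le1/2$ and $C_\alpha\log(1/\varepsilon)\le k\le n$. Then there is a quantum-proof strong $(k,\varepsilon)$-extractor on $n$ bits, computable in time $\mathrm{poly}(n)$, with*

$$d\le C_\alpha\log(n/\varepsilon)\qquad\text{and}\qquad m\ge(1-\alpha)k .$$

No bound on the dimension of $E$ is assumed. By [18], the seed length is optimal up to a constant factor whenever $k\le n/2$, and a condition of the form $k=\Omega(\log(1/\varepsilon))$ is necessary. In particular, privacy amplification against a passive quantum adversary needs only $O(\log(n/\varepsilon))$ bits of public communication.

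### 1.3 Outlook

We have not tried to optimize $C_\alpha$, and the construction is not practical as it stands. The method does not give the optimal entropy loss $2\log(1/\varepsilon)+O(1)$. It also does not decide whether the particular condenser of [12] is quantum-proof.

## 2 Technical Background and Notation

### 2.1 States, extractors and condensers

Logarithms are binary, *explicit* means computable in polynomial time, and *extractor* means quantum-proof strong extractor. We write $|V|$ for the length of a string and $F_y=F(\cdot,y)$. Strings are padded with zeros when needed.

States may have total trace less than one. This changes entropy thresholds by at most one bit, because the missing weight can be placed on an orthogonal flag with $X$ uniform. If (1) holds and $0\le M_{y,z}\le\mathbb 1$, then

$$\mathbb E_y\sum_z\operatorname{tr}(M_{y,z}\rho^y_z)\le\varepsilon+2^{-m}\,\mathbb E_y\sum_z\operatorname{tr}(M_{y,z}\rho_E). \tag{2}$$

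A seeded map is a *$(k\to k',\varepsilon)$-condenser* if, for every state of min-entropy at least $k$, there are states $\tilde\rho^y$ of min-entropy at least $k'$ with $\mathbb E_y\sum_z\|\rho^y_z-\tilde\rho^y_z\|_1\le\varepsilon$.

We use four standard facts. They follow from the definitions, the triangle inequality and the monotonicity of trace distance; compare [1, 6, 17].

* **(P1)** Giving the adversary a $b$-bit function of $X$ costs at most $b$ bits of min-entropy.
* **(P2)** A condenser followed by a matching extractor is an extractor, and the errors add.
* **(P3)** Outputs of extractors with independent seeds may be concatenated if each threshold is at most $k$ minus the number of earlier output bits. The errors add.
* **(P4)** A string that is $\varepsilon$-close to uniform given $W$, $E$ and the public seed may serve as the seed for extracting from $W$, at additional error $\varepsilon$.

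### 2.2 Known constructions

**Theorem 2 (Hashing, [23]).** *There is a constant $c_H$ such that, whenever $m\le k-4\log(1/\varepsilon)-c_H$, there is an explicit $(k,\varepsilon)$-extractor from $n$ to $m$ bits with seed length at most $c_H(m+\log(n/\varepsilon))$.*

**Theorem 3 (Trevisan's extractor, [6]).** *Fix $a\ge1$ and $\zeta\in(0,1)$, and let $n$ be large. On $n$ bits there are*

1. *an explicit $(n^\zeta,n^{-a})$-extractor with seed length $O(\log n)$ and output length $\lfloor n^{\zeta/2}\rfloor$;*
2. *for each $k\le n$, an explicit $(k,n^{-a})$-extractor with seed length $O(\log^3n)$ and output length $k-O(\log n)$.*

We also need combinatorial designs [16, 24]. For large $v$, $s=O(v)$ and $M\le2^v$, one can construct in time $2^{O(v)}$ a family of $M$ sets of size $s$, in a universe of size $O(v)$, with pairwise intersections of size at most $v/8$. Finally, the field $\mathbb F_{2^b}$ can be constructed in time $\mathrm{poly}(b)$ [21].

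## 3 Problem Setup

### 3.1 Modelling the source

We first treat the case where $\sigma$ is maximally mixed, and we work with square roots of states. Let $h$ be any dimension and put $\tau=h^{-1}\operatorname{tr}$. A *family* $\psi=(\psi_x)$ consists of matrices with $h$ rows. Families of a given shape form a Hilbert space with $\|\psi\|^2=\sum_x\tau(\psi_x\psi_x^*)$. For a function $f$ of $x$, put

$$T^\psi_f(z)=\sum_{x:\,f(x)=z}\psi_x\psi_x^*.$$

**Definition 4.** A family $\psi$ is *$(f,\kappa)$-light* if $T_f^\psi(z)\le2^{-\kappa}\mathbb 1$ for all $z$. It is a *source* if $\sum_x\psi_x\psi_x^*\le\mathbb 1$.

To *truncate* a source $\psi$ along $f$ at level $\kappa$, let $Q_z$ be the spectral projector of $T_f^\psi(z)$ onto the eigenvalues above $2^{-\kappa}$. Define an orthogonal projection on families by $(\mathcal Q\phi)_x=Q_{f(x)}\phi_x$. We call $\mathcal Q\psi$ the *heavy part* and $\psi-\mathcal Q\psi$ the *light part*, and we write $\mathrm{hv}_\kappa(f,\psi)=\|\mathcal Q\psi\|^2$.

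The quantity $\mathrm{hv}_\kappa$ is nondecreasing in $\kappa$. Any statement about families indexed by strings also applies with a function $W(x)$ in place of $x$: put the matrices in each fibre of $W$ side by side.

**Lemma 5 (Truncation).** *In the setting of Definition 4, the following hold.*

* *(a) If $f$ is a function of $g$, every $(f,\lambda)$-light family is $(g,\lambda)$-light. A sum of $N$ families that are $(f,\lambda)$-light is $(f,\lambda-2\log N)$-light.*
* *(b) Both parts of $\psi$ are sources, and the light part is $(f,\kappa)$-light. Moreover, $\sum_zQ_z\le2^\kappa\mathbb 1$ and $\sum_z\tau(Q_z)\le2^\kappa\|\psi\|^2$.*
* *(c) Let $\psi$ be $(g,\lambda)$-light. Both parts are $(g,\lambda)$-light if $f$ is a function of $g$, and $(g,\lambda-b)$-light if $f$ takes $b$-bit values.*
* *(d) If $\psi=\phi+\xi$ and $\phi$ is $(f,\lambda)$-light, then $\mathrm{hv}_\kappa(f,\psi)\le2^{1+\kappa-\lambda}\|\psi\|^2+2\|\xi\|^2$.*
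* *(e) If $\psi\ne0$ is $(\mathrm{id},\lambda)$-light with heavy part $\chi$, then $\rho_x=|f(x)\rangle\langle f(x)|\otimes\chi_x\chi_x^*/(h\|\psi\|^2)$ is a state of min-entropy at least $\lambda-\kappa$.*

*Proof.* (a) Fibres of $g$ lie inside fibres of $f$, and $\max_z\|T^\psi_f(z)\|_\infty^{1/2}$ is a norm of $\psi$.

(b) The projector $Q_z$ commutes with $T^\psi_f(z)$, and $Q_z\le2^\kappa T^\psi_f(z)$.

(c) In the first case, each fibre of $g$ is multiplied by a single projector. In the second, it splits into at most $2^b$ sets of that kind.

(d) By (b), $\|\mathcal Q\phi\|^2=\sum_z\tau(Q_zT^\phi_f(z))\le2^{\kappa-\lambda}\|\psi\|^2$.

(e) We have $\chi_x\chi_x^*\le2^{-\lambda}Q_{f(x)}$. By (b), the operator $\sum_z|z\rangle\langle z|\otimes Q_z/(h\|\psi\|^2)$ has trace at most $2^\kappa$. ∎

### 3.2 General side information

The model above loses only polynomial factors. The reason is that coherences between very different eigenvalues of $\sigma$ are negligible.

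**Proposition 6.** *Let $F$ be a seeded map on $n$ bits and let $\delta\ge2^{-n}$. Suppose that every $(\mathrm{id},k)$-light source, in every dimension, can be written for each seed as $\phi^y+\xi^y$, where $\phi^y$ is $(F_y,k')$-light and $\mathbb E\|\xi^y\|^2\le\delta$. Then $F$ is a $(k\to k'-\log(48n),\,24\sqrt{n\delta})$-condenser.*

*Proof.* Let $\rho_x\le2^{-k}\sigma$. Round the nonzero eigenvalues of $\sigma+\rho_E$ up to powers of two. This gives $\sigma'=\sum_j2^{-j}P_j$ with orthogonal projectors $P_j$ and $\operatorname{tr}\sigma'\le4$. Put $\bar\rho_x=\sum_jP_j\rho_xP_j$.

On the range of $P_j$, the matrices $(2^jP_j\rho_xP_j)^{1/2}$ form an $(\mathrm{id},k)$-light source. Apply the hypothesis, use $T^{\phi+\xi}\le2T^\phi+2T^\xi$, multiply by $2^{-j}$ and sum over $j$. The result is

$$\bar\rho^y_z\le2^{1-k'}\sigma'+\Delta^y_z,\qquad\Delta^y_z\ge0,\qquad\mathbb E\sum_z\operatorname{tr}\Delta^y_z\le8\delta .$$

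Now group the $P_j$ by the residue of $j$ modulo $v=6n$. The pinching inequality gives $\rho_x\le v(\bar\rho_x+D_x)$, where $D_x$ is the sum of the blocks $P_i\rho_xP_j$ with $i\ne j$ and $v\mid j-i$. Since $\rho_x\le\sigma'$,

$$\|P_i\rho_xP_j\|_1\le2^{-(i+j)/2}\operatorname{tr}P_i=2^{-(j-i)/2}\operatorname{tr}(2^{-i}P_i).$$

Summing over $j>i$ and including adjoints yields $\|D_x\|_1\le16\cdot2^{-3n}$. Hence

$$\rho^y_z\le2v\,2^{-k'}\sigma'+\Gamma^y_z,\qquad\Gamma^y_z\ge0,\qquad\mathbb E\sum_z\operatorname{tr}\Gamma^y_z\le144\,n\delta .$$

It remains to smooth, in the manner of [5]. If $RR^*\le A+B$ with $A,B\ge0$, then $R=A^{1/2}K_1+B^{1/2}K_2$ for contractions $K_1,K_2$. So, for each $y$, we can write $(\rho_z^y)^{1/2}=U_z+G_z$ with $U_zU_z^*\le2v2^{-k'}\sigma'$ and $G_zG_z^*\le\Gamma^y_z$.

If the total Frobenius norm of $(U_z)$ exceeds one, scale it down to one. This does not increase its distance from $((\rho_z^y)^{1/2})$. Then $\tilde\rho^y_z=U_zU_z^*$ has the claimed min-entropy, and

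$$\sum_z\|\rho_z^y-\tilde\rho_z^y\|_1\le2\Big(\sum_z\operatorname{tr}\Gamma^y_z\Big)^{1/2}.$$

Averaging over $y$ finishes the proof. ∎

## 4 Proof of the Main Theorem / Error Reduction

In this section we show that it suffices to reach error $1/n$. A *coarse extractor for $(n,k)$* is an explicit $(k/2,1/n)$-extractor on $n$ bits with seed length $O(\log n)$ and output length at least $\gamma k$, for a constant $0<\gamma\le1/8$. Section 5 constructs them.

We begin with the simplest form of the golfing scheme, in which all outputs are kept.

**Lemma 7.** *Let $\beta\ge0$ and $p\le1$. Suppose that $\mathbb E_y\,\mathrm{hv}_\beta(F_y,\phi)\le p\|\phi\|^2$ for every $(g,\lambda)$-light source $\phi$. Let $Z=(F_{y_1},\dots,F_{y_\nu})$ with independent seeds, and let $0<\eta<1$. Then every $(g,\lambda+\nu\beta)$-light source $\psi$ is the sum of a $(Z,(1-\eta)\nu\beta-2\nu)$-light family and a remainder $\xi$ with $\mathbb E\|\xi\|^2\le4^\nu p^{\eta\nu}$.*

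*Proof.* We split $\psi$ into pieces indexed by words in {success, failure}. A piece with $s$ successes after $j$ legs will be $(Z_{\le j},s\beta)$-light. On each fibre of $Z_{\le j}$ it will equal $\psi$ multiplied on the left by a fixed contraction. Both properties hold for $j=0$.

Truncate such a piece along $Z_{\le j+1}$ at level $(s+1)\beta$. Call the light part a success and the heavy part a failure. Both properties persist by Lemma 5.

Restricted to a fibre of $Z_{\le j}$ and multiplied by $2^{s\beta/2}$, the piece is a $(g,\lambda)$-light source. It does not depend on $y_{j+1}$. Applying the hypothesis to each fibre shows that a failure multiplies the expected squared norm by at most $p$.

There are $2^\nu$ final pieces. Put those with more than $\eta\nu$ failures into $\xi$, and apply Lemma 5(a) to the rest. ∎

**Lemma 8.** *Let $F$ be a $(k,\varepsilon)$-extractor with $d$ seed bits and $b$ output bits, and let $\beta\le b$. Every $(\mathrm{id},k+d+b)$-light source $\phi$ satisfies $\mathbb E_y\,\mathrm{hv}_\beta(F_y,\phi)\le(\varepsilon+2^{\beta-b})\|\phi\|^2$.*

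*Proof.* Assume $\phi\ne0$. Let $Q_{y,z}$ be the truncation projectors, and let $\Pi$ project onto the span of all their ranges. By Lemma 5(b), $\tau(\Pi)\le2^{d+\beta}\|\phi\|^2$. So $\rho_x=\Pi\phi_x\phi_x^*\Pi/(h\|\phi\|^2)$ has min-entropy at least $k$. Apply (2) with $M_{y,z}=Q_{y,z}$ and use $\sum_zQ_{y,z}\le2^\beta\mathbb 1$. ∎

**Proposition 9.** *Fix $\eta\in(0,1)$ and put $\ell=\log(n/\varepsilon)$. Suppose that $(n,k)$ has a coarse extractor and that $C\ell\le k\le n$, for a sufficiently large constant $C$. Then there is an explicit $(k\to(1-\eta)m,\varepsilon)$-condenser with seed length $O(\ell)$ and output length $m\in[\gamma k/2,\gamma k]$.*

The constants in $C$ and $O(\ell)$ depend on $\eta$, but the range of $m$ does not.

*Proof.* Put $\nu=\lceil16\ell/(\eta\log n)\rceil$, $b=\lfloor\gamma k/\nu\rfloor$, $m=\nu b$ and $\beta=b-\log n\ge0$. Cut the output of the coarse extractor to $b$ bits, and let $d$ be its seed length. Lemma 8 gives the hypothesis of Lemma 7 with $p=2/n$ and $\lambda=k/2+d+b$. Moreover, $\lambda+\nu\beta\le k$.

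Apply Lemma 7 with $\eta/2$ in place of $\eta$. The light family has level at least $(1-\eta/2)m-O(\ell)$. Since $n\ge C$ is large, the remainder has mean square at most

$$4^\nu(2/n)^{\eta\nu/2}\le n^{-\eta\nu/4}\le(\varepsilon/n)^4.$$

Now apply Proposition 6 with $\delta=(\varepsilon/n)^4$. ∎

The next lemma treats constant entropy rate, the case studied in [3]. We derive it by the recursion of [12] to keep the paper self-contained.

**Lemma 10.** *Suppose that $(m,m/4)$ has a coarse extractor for all large $m$. If $N\ge C\log(N/\varepsilon)$ for a sufficiently large constant $C$, there is an explicit $(N/2,\varepsilon)$-extractor from $N$ to $\lceil N/4\rceil$ bits with seed length $O(\log(N/\varepsilon))$.*

*Proof.* Put $\mu=\lceil32/\gamma\rceil$, $J=\lceil2\mu c_H\rceil$ and $\eta=1/(8J)$. Let $\varepsilon_0=\varepsilon N^{-c}$ and $\ell_0=\lceil\log(N/\varepsilon_0)\rceil$, with $c$ chosen below. Let $K$ be a large constant, and let $D$ be the least multiple of $J$ with $D\ge2\mu(K+c_H)\ell_0$.

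For $K\ell_0\le m\le N$ we construct an extractor $\mathrm{Ext}_m$ on $m$ bits with threshold $m/2$, seed length $D$ and output length $\lceil m/4\rceil$. It consists of several passes of the following form.

1. Apply Proposition 9 with threshold $m/4$ and error $\varepsilon_0$, using at most $K\ell_0$ seed bits. This gives a string $V$ of length $m'\in[\gamma m/8,\gamma m/4]$.
2. Write $V=(V_0,V_1,\dots,V_J)$ with $|V_j|=\lfloor m'/(2J)\rfloor$ for $j\ge1$. Using Theorem 2 with one common seed and error $\varepsilon_0$, hash each of $V_1,\dots,V_J$ to $s=\min\{D/J,\lfloor m'/(8J)\rfloor\}$ bits. Let $Y$ be the concatenation of the hashes.
3. If $s<D/J$, output $Y$. Otherwise output $\mathrm{Ext}_{|V_0|}(V_0,Y)$.

In the second case $K\ell_0\le4D\le|V_0|\le m/2$, so the recursion is well defined.

By (P2) we may assume that $V$ has min-entropy $(1-\eta)m'$. Summing over later blocks and using (P1) shows that $V_j$ has min-entropy at least $|V_j|-\eta m'$ given $(V_{<j},E)$. This is at least $|V_0|/2$ for $j=0$ and at least $m'/(4J)$ for $j\ge1$, so Theorem 2 applies when $K$ is large.

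Replace the hashes by uniform strings in the order $j=J,\dots,1$. This shows that $Y$ is $J\varepsilon_0$-close to uniform given $V_0$, $E$ and the seed. By (P4), a pass extracts at least $m'/16\ge\gamma m/128$ bits.

By (P3), at most $\mu$ passes give $\lceil m/4\rceil$ bits. They use at most $\mu(K\ell_0+c_HD/J+c_H\ell_0)\le D$ seed bits. The errors satisfy $e_m\le\mu((J+1)\varepsilon_0+e_{|V_0|})$, where the last term is absent if there is no recursive call. Hence

$$e_N\le(J+1)(2\mu)^{\log N}\varepsilon_0\le\varepsilon$$

for a suitable $c=c(\mu,J)$. The total number of calls is polynomial in $N$. ∎

**Proposition 11.** *Assume the hypothesis of Lemma 10. If $(n,k)$ has a coarse extractor and $C\log(n/\varepsilon)\le k\le n$ for a sufficiently large constant $C$, there is an explicit $(k,\varepsilon)$-extractor with seed length $O(\log(n/\varepsilon))$ and output length $\Omega(k)$.*

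*Proof.* Compose Proposition 9 for $\eta=1/2$ with Lemma 10, each with error $\varepsilon/2$. ∎

## 5 Constructing the Coarse Extractor

### 5.1 A moment bound for the heavy part

The following estimate is analogous to the moment bound on large overlaps in [11]. It does not require the truncations to commute.

**Lemma 12.** *Let $(f_u)_{u\in\{0,1\}^w}$ be functions such that any $q$ of them, with distinct indices, determine $g$. Suppose that $2^w\ge81q^2$ and $\kappa\le\lambda/q-2w$. Then every $(g,\lambda)$-light source $\psi$ satisfies*

$$\mathbb E_u\,\mathrm{hv}_\kappa(f_u,\psi)\le2^{-w/4}\|\psi\|^2 .$$

*Proof.* Let $\mathcal Q_u$ be the truncation along $f_u$, with projectors $Q_{u,z}$, and put $\mathcal A=\mathbb E_u\mathcal Q_u\ge0$. Write the left side as $p\|\psi\|^2=\langle\psi,\mathcal A\psi\rangle$. By Jensen's inequality,

$$p^{2q}\|\psi\|^2\le\langle\psi,\mathcal A^{2q}\psi\rangle\le\|\psi\|\;\mathbb E\|\mathcal Q_{u_{2q}}\cdots\mathcal Q_{u_1}\psi\|$$

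with independent $u_i$. The probability that fewer than $q$ distinct indices occur is at most $\binom{2^w}{q}(q2^{-w})^{2q}\le(4q2^{-w})^q$.

Otherwise, let $s$ be the first position at which $q$ distinct indices have occurred, and drop the later projections. Let $\mathbf z=(z_u)$ list the values of these $q$ functions, and put $B_{\mathbf z}=Q_{u_s,z_{u_s}}\cdots Q_{u_1,z_{u_1}}$. Since $\mathbf z$ determines $g$,

$$\|\mathcal Q_{u_s}\cdots\mathcal Q_{u_1}\psi\|^2\le2^{-\lambda}\sum_{\mathbf z}\tau(B_{\mathbf z}^*B_{\mathbf z})\le2^{q\kappa-\lambda}\|\psi\|^2 .$$

For the last step, remove the projectors from the middle of $B_{\mathbf z}^*B_{\mathbf z}$ in the order $i=s,\dots,2$. If $u_i$ occurred earlier, bound its projector by $\mathbb 1$. If not, its value appears nowhere else in what remains, and summing over that value costs $2^\kappa$. The final sum is $\sum_z\tau(Q_{u_1,z})\le2^\kappa\|\psi\|^2$.

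Taking $2q$-th roots gives

$$p\le2\sqrt q\,2^{-w/2}+2^{(q\kappa-\lambda)/(4q)}\le3\sqrt q\,2^{-w/2}\le2^{-w/4}.\qquad∎$$

We will apply this to polynomial evaluation. For a string $V$ cut into symbols $V_1,\dots,V_A\in\mathbb F_{2^b}$, put

$$P_V(u)=\sum_{i=1}^AV_iu^i.$$

For $w\le b$ we regard $\{0,1\}^w$ as a subset of the field. For any function $c(x)$ that does not depend on $u$, the values of $P_V(u)+c(x)$ at $A+1$ distinct points determine $V$.

### 5.2 The golfing scheme

**Definition 13 (Course).** Let $R\ge1$, and let $w_0,w_1,\dots$ be positive integers with $w_{r+1}/w_r\in\{\frac12,1,2\}$. Put $w_*=\min_rw_r$ and $S=w_0+\dots+w_R$.

A *node* $(r,t)$ has a *height* $r\ge0$ and a *time* $t$ divisible by $w_r$. It is a *hole* if $r=0$, it is *timed out* if $r\ge1$ and $t\ge8S$, and otherwise it is *active*.

At an active node, a *leg* reads the seed bits $t+1,\dots,t+w_r$. A *down edge* leads to height $r-1$ and an *up edge* to height $r+1$, each at the first admissible time that is at least $t+w_r$. The *course* consists of the nodes reachable from the start $(R,0)$.

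Each edge advances the time by at least $w_r$ and at most $2w_r$. This has the following consequences.

* A node has at most two incoming edges of each kind.
* A path has at most $I=8S/w_*$ legs.
* There are at most $10S/w_0$ holes, all at times at most $10S$.

An active node of height $r>R$ is preceded by a leg at height $r-1$, so $w_r\le2t<16S$. Thus $24S$ seed bits suffice for the whole course.

In each application, the start stores the input and every leg computes a shortened version of the data at its node. Each other active node, and each hole, stores the shortened data from its incoming down edges and the unchanged data from its incoming up edges. The data at time $t$ depend only on $x$ and the first $t$ seed bits. This is all that the extractor computes; the decompositions below belong to the analysis.

**Proposition 14 (Golfing).** *Suppose that each node $(r,t)$ carries a class of sources that depends only on the first $t$ seed bits. At timed-out nodes all sources are allowed. Suppose that every source $\phi$ in the class of an active node splits, depending on the bits of its leg, as*

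$$\phi=\phi^{\rm down}+\phi^{\rm up}+\phi^{\rm exit},\qquad\mathbb E\|\phi^{\rm up}\|^2\le2^{-\theta w_r}\|\phi\|^2 .$$

*Assume that each part has norm at most $\|\phi\|$, that the first two lie in the classes of the corresponding successors, and that $w_*\ge36/\theta$.*

*Then every source $\psi$ in the class of the start is a sum of at most $2^{9S/w_*}$ pieces and a remainder $\xi$. Each piece is an exit part or lies in the class of a hole, and*

$$\mathbb E\|\xi\|^2\le2^{-\theta S/2}\|\psi\|^2 .$$

*Proof.* Split recursively, keeping pieces that follow different paths separate. This produces at most $2^{I+1}\le2^{9S/w_*}$ terminal pieces. Let $\xi$ be the sum of those that time out.

Fix a path, and let $\Phi$ be the number of bits read in its upward legs. Different legs read disjoint bits. By successive conditioning, the piece on this path has expected squared norm at most $2^{-\theta\Phi}\|\psi\|^2$.

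For $r\le R$, the number of steps from $r$ to $r-1$ exceeds the number of steps from $r-1$ to $r$ by at most one. For $r>R$ it does not exceed that number. Since $w_r\le2w_{r-1}$, the downward legs read at most $S+2\Phi$ bits. The path therefore ends by time $2(S+3\Phi)$, and a timeout forces $\Phi\ge S$. Hence

$$\mathbb E\|\xi\|^2\le2^{18S/w_*}\,2^{-\theta S}\|\psi\|^2\le2^{-\theta S/2}\|\psi\|^2.\qquad∎$$

We apply this proposition three times. Exit parts occur only in the second application.

### 5.3 From arbitrary length to polynomial length

The first leg is a version of the condenser in [22]. Its classical analysis reconstructs the source from tables, which we replace by a telescoping sum of truncations.

**Lemma 15.** *There is an integer constant $c_0$ such that, for all large $N=2^v$, there is an explicit map $B$ from $N$ bits to at most $\sqrt N/4$ bits, with $c_0v$ seed bits, with the following property. If $\psi$ is an $(\mathrm{id},\lambda)$-light source and $\lambda\le N^{1/8}$, then*

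$$\mathbb E_y\,\mathrm{hv}_{\lambda-c_0v}(B_y,\psi)\le\|\psi\|^2/N .$$

*Proof.* Theorem 2 gives a $(k_H,N^{-2})$-extractor $H$ with $4v$ output bits, threshold $k_H=O(v)$ and seed length $s=O(v)$. Put $M=\lceil N^{1/8}\rceil$. Take sets $\Omega_1,\dots,\Omega_M$ of size $s$, in a universe of size $O(v)$, with pairwise intersections of size at most $v/8$.

Let $z_i=H(x,y|_{\Omega_i})$. Let $A_i$ be the table of the values that the $z_j$ with $j<i$ take when the bits of $y$ in $\Omega_i\cap\Omega_j$ are overwritten in all possible ways. Then $A_i$ does not depend on $y|_{\Omega_i}$, and for fixed $y$ it determines $z_{<i}$. Let $B$ consist of all $A_i$ and all $z_i$. Its length is at most $4vM^2N^{1/8}\le\sqrt N/4$.

Put $\lambda'=\lambda-k_H$. Truncate $\psi$ along $A_i$ at level $\lambda'$, with light part $\phi_i$ and heavy part $\chi_i$. Then $\phi_i$ is $(B_y,\lambda')$-light. Separately, let $\mathcal P_i$ be the truncation of $\psi$ along $z_{\le i}$ at level $2vi$, with projectors $P_{z_{\le i}}$. Since $\psi$ is a source, $\mathcal P_0=0$. Define

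$$\xi_i=\mathcal P_i(1-\mathcal P_{i-1})\chi_i .$$

Fix $y$ outside $\Omega_i$. By Lemma 5(e), $H$ extracts from $\chi_i$ given $(A_i,E)$. Apply (2) with the tests $P^\perp_{z_{<i}}P_{z_{\le i}}P^\perp_{z_{<i}}$, which are determined by $y$, $A_i$ and $z_i$. This gives

$$\mathbb E\|\xi_i\|^2\le N^{-2}\|\psi\|^2+2^{-4v}\,\mathbb E\sum_{z_{\le i}}\tau\big(P_{z_{\le i}}P^\perp_{z_{<i}}T^{\chi_i}(z_{<i})P^\perp_{z_{<i}}\big).$$

We have $T^{\chi_i}\le T^\psi$ on the fibres of $A_i$, and hence on those of $z_{<i}$. So $P^\perp_{z_{<i}}T^{\chi_i}(z_{<i})P^\perp_{z_{<i}}\le2^{-2v(i-1)}\mathbb 1$. Together with Lemma 5(b), this yields $\mathbb E\|\xi_i\|^2\le2N^{-2}\|\psi\|^2$.

Now use the identity

$$\mathcal P_i\psi=\mathcal P_i(\mathcal P_{i-1}\psi)+\mathcal P_i(1-\mathcal P_{i-1})\phi_i+\xi_i .$$

Each $\mathcal P_j$ acts by a single projector on every fibre of $B_y$, so both $\mathcal P_j$ and $1-\mathcal P_j$ preserve $(B_y,\lambda')$-lightness. By induction, $\mathcal P_M\psi$ is a sum of $M$ such light families and a remainder of norm at most $\sum_i\|\xi_i\|$. The family $(1-\mathcal P_M)\psi$ is also $(B_y,\lambda')$-light, because $2vM\ge\lambda$.

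Thus $\psi$ is a $(B_y,\lambda'-v)$-light family plus a remainder of mean square at most $2M^2N^{-2}\|\psi\|^2$. By Lemma 5(d),

$$\mathbb E_y\,\mathrm{hv}_{\lambda'-3v}(B_y,\psi)\le(2+4M^2)N^{-2}\|\psi\|^2\le\|\psi\|^2/N.$$

Choose $c_0$ so that $c_0v$ exceeds both $k_H+3v$ and the size of the universe. ∎

**Proposition 16.** *If $C\log n\le k\le n$ for a sufficiently large constant $C$, there is an explicit $(k\to k/3,\,1/(2n))$-condenser from $n$ bits to at most $k^{10}$ bits with seed length $O(\log n)$.*

*Proof.* Put $v_r=2^r\lceil8\log k\rceil$, $N_r=2^{v_r}$ and $w_r=c_0v_r$. Let $R\ge1$ be least with $N_R\ge n^8$. Then $S=O(\log n)$, so $S\le k/100$.

A node of height $r$ stores a string $W$ of $N_r$ bits, and its leg applies Lemma 15. Each of the at most four incoming strings has at most $N_r/4$ bits, so they fit. All lengths are polynomial in $n$, since $w_r\le16S$.

The class at $(r,t)$ consists of the $(W,k-t)$-light sources. Truncate along the output of the leg at level $k-t-w_r$. Send the light part down and the heavy part up. By Lemma 5(c), the heavy part remains $(W,k-t)$-light.

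Proposition 14 applies with $\theta=1/c_0$. The remainder has mean square at most $N_R^{-1/2}\le n^{-4}$.

Output the concatenation of the strings at all holes. It has at most $10SN_0/w_0\le k^{10}$ bits. By Lemma 5(a), the sum of the pieces is light for this output at level $k-10S-18S/w_0\ge k/2$. Proposition 6 completes the proof. ∎

### 5.4 From polynomial length to a few rows

Next we shorten the string by a constant factor in each leg. At some point its entropy drops to an intermediate value. The source then has enough entropy left, given that string, to supply a long seed.

**Proposition 17.** *Fix $a\ge1$, let $n$ be large and let $n^{1/20}\le k\le n$. There is an explicit map with seed length $O(\log n)$ that outputs $O(\log^2(2n/k))$ strings, called rows, of $m=\lfloor k/50\rfloor$ bits each, with the following property. Every $(\mathrm{id},k)$-light source is a sum of $n^{O(1)}$ sources, each $(V,0.9m)$-light for some row $V$, and a remainder of mean square at most $n^{-a}$.*

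*Proof.* Put $b=\lfloor k/16\rfloor$ and let $R$ be least with $4^{R+1}b\ge n$. Then $1\le R\le\log n$ and $R=O(\log(2n/k))$. Take all $w_r$ equal to $w=\lceil K\log n/R\rceil$, with $K=\max\{144,8(a+1)\}$. The course has $I=8(R+1)$ and $O(R^2)$ active nodes, and $K\log n\le S=O(\log n)$.

A node of height $r$ stores a string $W$ of $4^{r+1}b$ bits. Its leg cuts $W$ into 16 symbols and computes $W'=P_W(u)$, where $u$ consists of the bits of the leg. Each incoming string has $4^rb$ bits, so they fit. Heights are $O(R)$, so all lengths are polynomial in $n$.

The class of the node consists of the sources that are both $(W,k/2)$-light and $(\mathrm{id},k)$-light. We split such a source in two steps.

1. Truncate along $W'$ at level $k/40$ and send the heavy part up. Since $k/40\le k/34-2w$, Lemma 12 with $q=17$ gives $\theta=1/4$.
2. Truncate the light part along $W'$ at level $k/2$. Send the new light part down, and let the new heavy part exit.

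Lemma 5(b,c) shows that the classes are respected. Proposition 14 leaves $n^{O(1)}$ pieces and a remainder of mean square at most $n^{-a-1}$. A piece at a hole is $(W,k/2)$-light with $|W|\le k/4$. Its squared norm is therefore at most $2^{-k/4}$, and we add it to the remainder.

For each active node, output the row

$$V=\mathrm{Ext}_2\big(W',\mathrm{Ext}_1(x,y')\big). \tag{3}$$

Here $y'$ is one further seed, shared by all nodes. The extractor $\mathrm{Ext}_1$ comes from Theorem 3(1) and has threshold at most $k/2$. The extractor $\mathrm{Ext}_2$ comes from Theorem 3(2) and has threshold $k/40$ and output length $m$. Both have error $n^{-a'}$ for a large constant $a'$. The output of $\mathrm{Ext}_1$ is cut to the required seed length.

Fix the seed of the course, and let $\chi$ be an exit piece at this node. Consider the state $(\chi_x\chi_x^*/h)$. By Lemma 5(e), $X$ has min-entropy at least $k/2$ given $(W',E)$. Since $\chi$ is $(W',k/40)$-light, $W'$ has min-entropy at least $k/40$ given $E$. By (P4), $V$ is $2n^{-a'}$-close to uniform given $(y',E)$. Now (2) and Lemma 5(b) give

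$$\mathbb E_{y'}\,\mathrm{hv}_{0.9m}(V,\chi)\le2n^{-a'}+2^{-0.1m}.$$

Keep the light part of each exit piece and add its heavy part to the remainder. The number of pieces does not depend on $a'$, so a large enough $a'$ gives the claim. ∎

### 5.5 Merging the rows

It remains to combine a slowly growing number of rows into one string, while losing only a constant factor of entropy.

**Proposition 18.** *Fix $a\ge1$, let $m$ be large and let $L\le\log\log m$. There is an explicit map $Z$, with seed length $O(\log m)$, from $L$ rows of $m$ bits to at most $m/5$ bits, with the following property. Every source that is $(V,0.9m)$-light for some row $V$ is the sum of a $(Z_y,m/40)$-light family and a remainder of mean square at most $m^{-a}$.*

*Proof.* We first build a map with a short output and a proportionally short seed. We then repeat it using Lemma 7.

*Parameters.* Let $R\ge1$ be least with $4^{R+1}\ge L$. Put

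$$I=8(2^{R+1}-1),\qquad A=12(I+1),\qquad G=A^{I+1},\qquad b=\lceil m/G\rceil,$$

$$w_*=16\Big\lceil\frac{300\,a\log m}{2^RG}\Big\rceil,\qquad w_r=2^{\max\{R-r,0\}}w_* .$$

Then $S=(2^{R+1}-1)w_*$, so $I=8S/w_*$ as before. Since $I=O(\sqrt{\log\log m})$, we have $G=(\log m)^{o(1)}$. It follows that $w_*\ge\sqrt{\log m}$ and $b=m^{1-o(1)}$, and that

$$4800\,a\log m\le SG=O(\log m).$$

Put $b_j=bA^{I+1-j}$ for $0\le j\le I+1$, and pad the input rows to $b_0\le m+G$ bits.

*One merge.* Suppose that rows $V^{(1)},V^{(2)},\dots$ each consist of between $A$ and $G$ symbols of $b'\ge b$ bits. Their *merge* is $\sum_iP_{V^{(i)}}(u_i)$, with independent $w$-bit points $u_i$, where $w_*/16\le w\le S$.

Let a source $\phi$ be $(V,\varrho|V|)$-light for one of these rows, with $\varrho\le1$, and let $V$ have $A'$ symbols. Fix the points of the other rows and apply Lemma 12 with $q=A'+1$. This is allowed at level $(\varrho-2/A)b'$, because $2^w\ge81(G+1)^2$ and

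$$\frac{\varrho A'b'}{A'+1}-2w\ge\Big(\varrho-\frac2A\Big)b' .$$

So the heavy part of $\phi$ along the merge has mean square at most $2^{-w/4}\|\phi\|^2$. By Lemma 5(c), it is still light for $V$ at level $\varrho|V|-b'\ge(\varrho-1/A)|V|$. In either outcome, the ratio of level to length falls by at most $2/A$.

*The course.* A node of height $r$ stores at most $4^{r+1}$ rows. The leg at time $jw_*$ merges them in groups of at most 16, with symbols of $b_{j+1}$ bits. All groups use the same 16 points of $w_r/16$ bits each. The rows present at that time have lengths among $b_0,\dots,b_j$, so they have between $A$ and $G$ symbols. Each incoming edge of a node of height $r$ brings at most $4^r$ rows, so they fit.

The class at time $t$ consists of the sources that are $(V,\varrho_t|V|)$-light for some stored row $V$, where

$$\varrho_t=\frac23-\frac2A\min\{t/w_*,\,I\}.$$

Truncate along the merge of the group containing $V$. Send the light part down and the heavy part up. By the analysis of one merge, Proposition 14 applies with $\theta=1/64$. It gives $2^{o(S)}$ pieces at holes and a remainder of relative mean square at most $2^{-S/128}$.

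There are at most $10S/w_0\le20$ holes, with at most two rows each. Let $F$ be the merge of all these rows, with $b$-bit symbols and fresh $S$-bit points. Then $F$ uses at most $64S$ seed bits in total. Since $2/3-2(I+1)/A=1/2$, each piece is $(F_y,b/2)$-light up to a part of relative mean square at most $2^{-S/4}$.

Every source $\phi$ that is $(V,0.7m)$-light for an input row $V$ lies in the class of the start. Lemma 5(a,d) therefore gives, for such $\phi$,

$$\mathbb E_y\,\mathrm{hv}_{b/3}(F_y,\phi)\le2^{o(S)}\big(2^{-b/6}+2^{-S/128}+2^{-S/4}\big)\|\phi\|^2\le2^{-S/200}\|\phi\|^2 .$$

*Repetition.* Apply Lemma 7 with $g=V$, $\lambda=0.7m$, $\beta=b/3$, $\eta=1/2$ and $\nu=\lfloor m/(5b)\rfloor\in[G/6,G/5]$. We have $\lambda+\nu\beta\le0.9m$. The output has $\nu b\le m/5$ bits, and the seed has at most $64S\nu=O(\log m)$ bits. The light family has level $\nu b/6-2\nu\ge m/40$. The remainder has mean square at most

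$$4^\nu2^{-S\nu/400}\le2^{-SG/4800}\le m^{-a}.\qquad∎$$

### 5.6 Completing the proof

**Proposition 19.** *For large $n$ and $n^{1/20}\le k\le n$, there is an explicit $(k,1/n)$-extractor with seed length $O(\log n)$ and output length $\Omega(k)$.*

*Proof.* Apply Proposition 17 three times, first to $x$ and then to the concatenation of the rows just produced. The numbers of rows are successively

$$O(\log^2n),\qquad O((\log\log n)^2),\qquad O((\log\log\log n)^2),$$

and their length stays $\Theta(k)$. Then apply Proposition 18. The output $W$ has at most $k/2$ bits.

In the analysis, each stage is applied separately to the $n^{O(1)}$ sources left by the earlier stages. Choose its constant $a$ large enough to compensate for their number. By Lemma 5(a), every $(\mathrm{id},k)$-light source is then a $(W,\Omega(k))$-light family plus a remainder of mean square at most $n^{-4}$. By Proposition 6, the map $x\mapsto W$ is a $(k\to\Omega(k),1/(3n))$-condenser.

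Finally, output $\mathrm{Ext}_2(W,\mathrm{Ext}_1(x,y'))$ as in (3), with the threshold and output length of $\mathrm{Ext}_2$ adjusted to this condenser and both errors equal to $n^{-2}$. By (P1), $X$ has min-entropy at least $k/2$ given $(W,E)$. Facts (P4) and (P2) give the claim. ∎

*Proof of the Main Theorem.* Proposition 19 supplies coarse extractors whenever $k\ge2n^{1/20}$. In particular, the hypothesis of Lemma 10 holds, so Proposition 11 is available.

Let $C\log n\le k\le n$, for a large constant $C$. Proposition 16 condenses the input to $n'=\lceil k^{10}\rceil$ bits of min-entropy $k/3$, with error $1/(2n)$. The pair $(n',k/3)$ has a coarse extractor, and $\log(2nn')=O(\log n)$. Apply Proposition 11 to this pair with error $1/(2n)$. By (P2) we obtain a $(k,1/n)$-extractor on $n$ bits with seed length $O(\log n)$ and output length $\Omega(k)$.

Thus every pair with $2C\log n\le k\le n$ has a coarse extractor. Apply Proposition 11 once more. For absolute constants $C',c'>0$ and all $k\ge C'\log(n/\varepsilon)$, this gives a $(k,\varepsilon)$-extractor with seed length $O(\log(n/\varepsilon))$ and at least $c'k$ output bits.

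Put $\nu=\lceil1/(c'\alpha)\rceil$. If $\alpha k\ge C'\log(n\nu/\varepsilon)$, use this extractor with threshold $\alpha k$ and error $\varepsilon/\nu$. Repeat it with independent seeds until at least $(1-\alpha)k$ bits have been produced. At most $\nu$ repetitions are needed, and (P3) applies.

Otherwise $k=O_\alpha(\log(n/\varepsilon))$, and Theorem 2 already has the required seed length. It can output $\lceil(1-\alpha)k\rceil$ bits because $k\ge C_\alpha\log(1/\varepsilon)$. ∎

## 6 Conclusion

We have shown that quantum side information changes the seed length needed to extract a fixed fraction of the min-entropy by at most a constant factor, for all $k\le n/2$. Most of the work takes place at inverse polynomial error, where an unbounded number of condensing steps must share $O(\log n)$ random bits. Truncating the current residual turns each failure into a valid source for a later attempt. The golfing scheme then charges the final error to the total number of bits spent on failures. Proposition 14 uses nothing specific to extractors and may apply to other multi-stage constructions against quantum adversaries.
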